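\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,a4,indentfirst}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\step}[2]{\medskip{\sc Step #1:} #2\\}

\begin{document}

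\title{Integrability and chaos for the Kirchhoff-Routh flow in bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the motion of $N$ point vortices with strengths $\la_1,\dots,\la_N$ in a smooth bounded domain $\Om\subset\R^2$. If the strengths have the same sign we prove that the flow has positive topological entropy on every sufficiently low energy level, unless $N=1$, or $N=2$ and $\Om$ is a disc or a concentric annulus. In the excluded cases the entropy is zero. No genericity, convexity or closeness to a disc is assumed. It follows that the two-vortex problem has a second analytic first integral if and only if $\Om$ is a disc or a concentric annulus. We also prove this for two vortices of opposite sign, provided $\la_2/\la_1$ avoids a countable set which does not depend on $\Om$.
\end{abstract}

\section{Introduction and main results}\label{sec:intro}

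We ask in which domains the motion of point vortices is integrable, and in which it is chaotic. Let $\Om\subset\R^2=\C$ be a bounded domain of class $C^\infty$ with Dirichlet Green function $G_\Om(x,x')=-\frac1{2\pi}\log|x-x'|-H_\Om(x,x')$. We write $g=2\pi G_\Om$ and $\log r(x)=-2\pi H_\Om(x,x)$. Up to a positive factor, the Kirchhoff-Routh path function \cite{Lin} for the strengths $\la_1,\dots,\la_N\in\R\setminus\{0\}$ is
\[
 \cH(x_1,\dots,x_N)=\sum_{j=1}^N\la_j^2\log r(x_j)+2\sum_{i<j}\la_i\la_j\,g(x_i,x_j).
\]
It is real analytic on $\cF_N\Om=\{x\in\Om^N:x_i\ne x_j\text{ for }i\ne j\}$, and the vortices obey
\begin{equation}\label{eq:HS}
 \la_j\dot x_j=J\nabla_{x_j}\cH(x),\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\end{equation}

Bartsch, Micheletti and Pistoia \cite{BMP} showed that the equilibria of \eqref{eq:HS} are non-degenerate in a generic domain. One of their motivations was the search for periodic, homoclinic and heteroclinic solutions. Behind this lies the expectation that \eqref{eq:HS} is chaotic unless a symmetry prevents it. A single vortex is always integrable. So are two vortices in a disc or an annulus centered at $0$, because $\sum_j\la_j|x_j|^2$ is conserved. We shall show that for vortices of one sign there is no other exception, generic or not.

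We call $\Om$ {\em radial} if it is a disc or is bounded by two concentric circles. We call an energy level $\cH^{-1}(c)$ {\em chaotic} if it contains a compact invariant set on which the flow has positive topological entropy. Our main result is the following classification.

\begin{thm}\label{thm:main}
Let $\Om\subset\R^2$ be a bounded domain of class $C^\infty$, and let $\la_1,\dots,\la_N$ have the same sign.
\begin{itemize}
\item[a)] If $N\ge3$, or if $N=2$ and $\Om$ is not radial, then there exists $c_0\in\R$ such that $\cH^{-1}(c)$ is chaotic for every $c\le c_0$.
\item[b)] If $N=1$, or if $N=2$ and $\Om$ is radial, then no energy level is chaotic.
\end{itemize}
\end{thm}

\begin{rem}\rm
a) The closest earlier work known to us is that of F\'ejoz and Wang \cite{FW}, who construct periodic orbits and invariant tori for two vortices in a bounded domain. They also report a proof of non-integrability for generic deformations of the disc and equal or nearly equal strengths. Non-integrability results for special strengths are known for four vortices in the plane \cite{KC,Zi} and for three in the half-plane \cite{Ya}. We work in the regime where two vortices overtake each other near the same boundary component. In \cite{FW} this regime is singled out as not being perturbative.

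b) The proof of a) yields a return map which has the full shift on two symbols as a factor. Every periodic sequence is realized by a periodic solution, up to a rotation if $\Om$ is radial. Periodic solutions in general domains have been found before, for instance in \cite{BDG,BG}. In \cite{BDG} identical vortices travel along the boundary, far from each other. In our solutions two of the vortices form a leapfrogging pair.

c) The mechanism is as follows. Two vortices at a distance of order $\eps$ from the boundary, travelling at almost the same speed, attract each other through an inverse square potential. If they are weakly bound then the time between two encounters is very sensitive to their binding energy. Each encounter changes this energy by a non-zero constant times $\eps^2|\log\eps|\,\ka'$, up to $O(\eps^2)$, where $\ka$ is the curvature of the boundary. Because of the logarithm this local term dominates all contributions of the unknown function $H_\Om$. The passage from such a return map to symbolic dynamics is modelled on the Sitnikov problem \cite{Mo} and on the anti-integrable limit \cite{AA}. The remaining vortices are confined by a convexity argument going back to Hartman \cite{Ha}.
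\end{rem}

For $N=2$ we obtain an answer to the vortex version of Birkhoff's question on integrable billiard tables. Here we can also admit opposite signs.

\begin{thm}\label{thm:two}
There is a compact countable set $\cE\subset(-\infty,0)$, with no accumulation point except possibly $-1$, such that the following holds. Let $N=2$ and $\la_2/\la_1\notin\cE$. Then for every bounded domain $\Om$ of class $C^\infty$ the following are equivalent:
\begin{itemize}
\item[(i)] $\Om$ is radial;
\item[(ii)] there is a real analytic first integral $I:\cF_2\Om\to\R$ with $dI\wedge d\cH\not\equiv0$;
\item[(iii)] no energy level is chaotic.
\end{itemize}
If $\Om$ is not radial then every sufficiently low energy level contains a hyperbolic periodic orbit with a transversal homoclinic orbit.
\end{thm}

Nothing is assumed in (ii) about the behavior of $I$ near collisions or near $\pa\Om$.

Our results for mixed signs are not complete. The set $\cE$ consists of $-1$ and of the numbers $-\ga^{\pm1}$ where $\ga$ is a zero of the explicit integral \eqref{eq:M}. We do not know whether Theorem~\ref{thm:two} holds for these ratios. The ratio $-1$ leads to a billiard problem; see \cite{DGK,FW}. We do not treat $N\ge3$ vortices of mixed sign. As in \cite{BMP} we use the Dirichlet Green function, which is the hydrodynamic one if $\Om$ is simply connected.

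\section{Expansion of $\cH$ near the boundary}\label{sec:exp}

We fix a component $\Ga$ of $\pa\Om$, parametrized by arc length $s\in\R/L\Z$ with $\Om$ on its left, and write $\ka(s)$ for its curvature. The point at distance $d$ on the inner normal at $s$ receives the coordinates $(s,y)$, where $y=d-\frac12\ka(s)d^2$. In a collar of $\Ga$ the area form is $ds\wedge dy$, and the metric is
\begin{equation}\label{eq:metric}
 (1-2\ka y)\,ds^2+(1+2\ka y)\,dy^2+O(y^2).
\end{equation}
Smooth will mean $C^\infty$ up to $y=0$. For two points $x_j=(s_j,y_j)$ we set $\si=s_1-s_2$ and $\eta=y_1-y_2$. Let $g_0$, $r_0$ be the functions $g$, $r$ of the component $\Om_0$ of $(\C\cup\{\infty\})\setminus\Ga$ which contains $\Om$.

\begin{prop}\label{prop:green}
In a collar of $\Ga$ there holds:
\begin{itemize}
\item[a)] $g-g_0=y_1y_2\,k(x_1,x_2)$ with $k$ smooth and symmetric, and $k<0$ on $\Ga\times\Ga$.
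\item[b)] $y^{-2}\log(r_0/2y)$ and $y^{-2}\log(r/2y)$ are smooth.
\item[c)] $2g_0=\log(1+4y_1y_2/D)$, where $D$ is smooth, positive for $x_1\ne x_2$, and
\[
 D=\si^2+\eta^2-\ka(s_1)(y_1+y_2)(\si^2-\eta^2)+O\big((|\si|+y_1+y_2)^4\big).
\]
\end{itemize}
\end{prop}

\begin{proof}
a) As a function of $x_1$, the difference $g-g_0$ is harmonic, vanishes on $\Ga$, and equals $-g_0(x_1,x_2)$ on $\pa\Om\setminus\Ga$. These data are smooth in $x_2$ and vanish for $x_2\in\Ga$. This gives the factorization. The sign assertion is meant, and will be used, only when $\pa\Om\ne\Ga$; otherwise $k=0$. It follows from Hopf's lemma, applied first in $x_1$ and then in $x_2$.

b) A Riemann map $f$ of $\Om_0$ onto the unit disc is smooth with $f'\ne0$ in the collar, and $r_0=(1-|f|^2)/|f'|$. Let $\tilde f$ be the M\"obius map which agrees with $f$ to second order at a point of $\Ga$. Then $|\tilde f|=1$ is the osculating circle or line, so along the normal
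\[
 r_0=(1-|\tilde f|^2)/|\tilde f'|+O(d^3)=2d-\ka d^2+O(d^3).
\]
Moreover $\log r-\log r_0=y^2k(x,x)$.

c) The formula for the Green function of the disc yields the representation of $g_0$ with
\[
 D=|x_1-x_2|^2\cdot\frac{4y_1y_2}{r_0(x_1)r_0(x_2)}\cdot\frac{|f(x_1)-f(x_2)|^2}{|x_1-x_2|^2\,|f'(x_1)f'(x_2)|}.
\]
The second factor is $1+O(y_1^2+y_2^2)$ by b). The third is smooth, positive, symmetric and equal to $1$ on the diagonal, hence it is $1+O(|x_1-x_2|^2)$. Up to terms of order four, the first is the metric \eqref{eq:metric} at the coordinate midpoint applied to $(\si,\eta)$.
\end{proof}

Now we write $(\si,y_1,y_2)=\eps(\xi,a,b)$ and define
\[
 V^0=\la_1\la_2\log\frac{\xi^2+(a+b)^2}{\xi^2+(a-b)^2},\qquad
 V^1=-(a+b)\big(\xi^2-(a-b)^2\big)\frac{\pa V^0}{\pa(\xi^2)}.
\]
We need an expansion which is uniform for large $\xi$, and therefore set
\[
 \si=\rho\cos\al,\qquad \eps=\rho\sin\al,\qquad \theta=\sin\al=\eps/\rho .
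\]
A function is called {\em regular} if it is smooth in $(\rho,\al)\in[0,\rho_0]\times[0,\pi]$ and in the remaining variables. The first derivatives of a regular function $W$ with respect to the remaining variables are bounded, and
\begin{equation}\label{eq:regular}
 W_\si=O(1+\theta/\rho).
\end{equation}

\begin{cor}\label{cor:pair}
Let $s$ be a fixed affine combination of $s_1$ and $s_2$. Suppose that $a,b$ stay in a compact subset of $(0,\infty)$ and that $\xi^2+(a-b)^2$ is bounded away from $0$. Then for $\rho\le\rho_0$ small
\[
\begin{aligned}
 &\la_1^2\log r(x_1)+\la_2^2\log r(x_2)+2\la_1\la_2g(x_1,x_2)\\
 &\hspace{2cm}=\la_1^2\log(2\eps a)+\la_2^2\log(2\eps b)+V^0+\eps\ka(s)V^1+\eps^2W
\end{aligned}
\]
with $W$ regular. The same is true for $g_0$, $r_0$.
\end{cor}

\begin{proof}
The function $D/\rho^2$ is regular and bounded away from $0$. Hence $2\la_1\la_2g_0$ is $\theta^2$ times a regular function. We expand the latter in $\rho$ at fixed $\al$. The terms of order $0$ and $1$ give $V^0+\eps\ka V^1$, and the remainder contains the factor $\theta^2\rho^2=\eps^2$. The other terms are covered by Proposition~\ref{prop:green} a), b).
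\end{proof}

If all boundary components are circles then the curvature carries no information, and we use the following facts instead.

\begin{prop}\label{prop:circle}
Suppose that $\pa\Om$ consists of circles, the outer one being $\Ga=\{|x|=1\}$.
\begin{itemize}
\item[a)] If $z\in\Om$ and $\pa_yg(\cdot,z)$ is constant on $\Ga$, then $\Om$ is the disc and $z=0$.
\item[b)] If $\Om$ is not radial then $k(x,x)$ is not constant on $\Ga$.
\item[c)] If $\Om$ is not radial then there are $z_*\in\Om$, an integer $m\ge1$, and analytic coordinates $(z_1,z_2)$ centered at $z_*$ in which $\log r=\log r(z_*)+z_1^{2m}-z_2^2$.
\end{itemize}
\end{prop}

\begin{proof}
a) On $\Ga$ the function $g(\cdot,z)$ has the Cauchy data of a multiple of $\log|x|$. By unique continuation it is such a multiple, and the claim follows.

b) With complex derivatives, $l(x)=\pa_{x_1}\pa_{x_2}\big(g+\log|x_1-x_2|\big)\big|_{x_1=x_2=x}$ is holomorphic in $\Om$. The corresponding function of a disc, or of the exterior of a disc, vanishes. We apply Proposition~\ref{prop:green} a) to each boundary circle and obtain $4l\nu^2=k(x,x)<0$ on $\pa\Om$, where $\nu\in\C$ is the unit normal. If $k(x,x)=k_0$ on $\Ga$, then $4x^2l(x)=k_0$ on $\Ga$, hence in $\overline\Om$. Thus $\nu^2/x^2>0$ on $\pa\Om$, so all circles are centered at $0$.

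c) The function $\log r$ is analytic, and $\Delta\log r$ is $-4\pi$ times the Bergman kernel on the diagonal \cite{Su}, hence negative. By the splitting lemma, near a critical point $\log r$ has the form ${\rm const}-z_2^2$ or ${\rm const}\pm z_1^j-z_2^2$ with $j\ge2$. So the critical set consists of finitely many closed curves and isolated points. In the Poincar\'e-Hopf formula the curves and the points with $j$ odd contribute $0$, and the isolated maxima contribute $1$. The Euler characteristic of $\Om$ is at most $0$. If c) fails, then $\Om$ is therefore doubly connected and the maximum of $r$ is attained on a closed curve.

In that case $\Om$ is the image of an annulus $\Om'$ centered at $0$ under a M\"obius map with a pole $w_0\ne0,\infty$. In the variable $w\in\Om'$ we have $\log r=\log r_{\Om'}(w)-2\log|w-w_0|+{\rm const}$. The angular derivative vanishes only on the line through $0$ and $w_0$, a contradiction.
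\end{proof}

\section{The return map of a leapfrogging pair}\label{sec:return}

In this section we assume the hypotheses of Theorem~\ref{thm:main} a). We may suppose that all $\la_j>0$ and that $m_j:=\la_j^2$ satisfy $m_1+m_2=1$. The vortices $x_1,\dots,x_n$ will be close to $\Ga$, where $\Ga$ and $n\ge2$ are chosen as follows.
\begin{itemize}
\item[(I)] Some component $\Ga$ of $\pa\Om$ is not a circle. Then $n=N$.
\end{itemize}
Otherwise we may assume that the outer component $\Ga$ is the unit circle, and there are three more cases.
\begin{itemize}
\item[(II)] $\Om$ is radial and $N\ge3$. Then $n=N-1$.
\item[(III)] $\Om$ is not radial and $N\ge3$. Then $n=N-1$.
\item[(IV)] $\Om$ is not radial and $N=2$. Then $n=2$.
\end{itemize}
We first bring all cases into one form. For $j\le n$ we set $y_j=\eps\la_jp_j$, and we measure time in units of $\eps$. Then $m_j\dot s_j=\cH_{p_j}$ and $m_j\dot p_j=-\cH_{s_j}$. For the first two vortices we use $\mu=m_1m_2$ and
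\[
 s=m_1s_1+m_2s_2,\quad p=m_1p_1+m_2p_2,\quad \si=s_1-s_2,\quad q=p_1-p_2 .
\]
Their Poisson bracket is $\{f,h\}=f_sh_p-f_ph_s+\mu^{-1}(f_\si h_q-f_qh_\si)$. In $V^0$ and $V^1$ we now have $a=\la_1p_1$, $b=\la_2p_2$.

In case (I) we set $u=0$.

In case (II) the coordinates $(s,y)$ are the polar angle and $\frac12(1-|x|^2)$. We reduce by rotations. Thus we replace $s_j$ by $s_j-s_N$ and fix the first integral $\sum_{j=1}^N\la_jy_j=\la_Ny_*$, where $x_*=(0,y_*)$ is a point of $\Om$ other than the center. The terms of $\cH$ involving $x_N$ become a smooth function of $x_1,\dots,x_n$. To first order in $y_1,\dots,y_n$ it equals ${\rm const}+\sum_{j\le n}\la_jy_ju(s_j)$, with $u=2\la_N\pa_yg(\cdot,x_*)|_\Ga+{\rm const}$.

In case (III) the vortex $z=x_N$ will be near the point $z_*$ from Proposition~\ref{prop:circle}. We fix a base point $z_0$ near $z_*$ and set $\Phi(z)=m_N\log\big(r(z)/r(z_0)\big)$ and $u=2\la_N\pa_yg(\cdot,z)|_\Ga$. Then
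\begin{equation}\label{eq:z}
 \la_N\dot z=\eps J\nabla\Phi(z)+O(\eps^2).
\end{equation}
The dependence on $z$ is usually suppressed. In the other cases $z$ is absent and $\Phi=0$.

By Proposition~\ref{prop:green} and Corollary~\ref{cor:pair} we can now write
\begin{equation}\label{eq:normal}
\begin{aligned}
 \cH&=c+h_0+\sum_{j=3}^nm_jh_j+\Phi+\eps\de W,\\
 h_0&=\log p-\mu e+\de U,\qquad h_j=\log p_j+\eps p_ju(s_j),\\
 \mu e&=\mu e^0-\eps\ka(s)V^1-\eps^2W^0,\\
 \mu e^0&=\log p-m_1\log p_1-m_2\log p_2-V^0 .
\end{aligned}
\end{equation}
Here $c=\sum_{j\le n}m_j\log\eps+{\rm const}$, and $W$ is regular as long as $s,s_3,\dots,s_n$ stay apart. In cases (I)--(III) we take
\[
 \de=\eps,\qquad W^0=0,\qquad U=m_1p_1u(s_1)+m_2p_2u(s_2).
\]

In case (IV) the function $\cH$ is the Hamiltonian of the disc plus $\sum_{i,j}\la_i\la_jy_iy_jk(x_i,x_j)$. We split $k|_{\Ga\times\Ga}=\bar k(s_1-s_2)+\tilde k(s_1,s_2)$, where $\bar k$ is the mean over simultaneous rotations, and take
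\[
 \de=\eps^2,\qquad U=\sum_{i,j=1}^2m_im_jp_ip_j\tilde k(s_i,s_j),\qquad u(s)=\tilde k(s,s).
\]
The function $W^0$ collects the remainder from Corollary~\ref{cor:pair} for the disc and the terms with $\bar k$. It is regular and independent of $s$. For $\theta=0$ and $p_1=p_2=1$ it equals $\mu v(\si)$, with the smooth even function
\[
 v(\si)=\sin^{-2}(\si/2)-4\si^{-2}+2\bar k(\si)+{\rm const}.
\]
In cases (I)--(III) we set $v=0$. By Proposition~\ref{prop:circle}, in all four cases
\begin{equation}\label{eq:psi}
 \psi:=4u-(\la_1+\la_2)\ka\quad\text{is not constant in $s$.}
\end{equation}
We write $\phi=\psi'/\sqrt2$.

If $n\ge3$ we describe the vortices $x_3,\dots,x_n$ by
\[
 Q_j=s_j-s,\qquad Z_j=(h_0-h_j)/\eps,\qquad 0<Q_3<\dots<Q_n<L .
\]
We regard the pair as one particle with $s_0=s$, $m_0=1$, $Q_0=0$. Let $\overline W(Q)$ be the mean of $W$ over $s$ at fixed $Q$, taken at $\rho=\theta=0$ and $p_1=\dots=p_n=1$. Its gradient depends neither on $z$ nor on the sign of $\si$, because these enter only through functions of a single $s_j$. On $\Ga\times\Ga$ the function $4/D-4/\si^2$ is smooth near the diagonal. Therefore $\nabla\overline W-\nabla S$ is bounded, where
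\[
 S(Q)=\Big(\frac{2\pi}L\Big)^2\sum_{i<j}\frac{m_im_j}{\sin^2\big(\pi(Q_j-Q_i)/L\big)},\qquad i,j\in\{0,3,\dots,n\}.
\]
The function $S$ is convex and tends to $\infty$ at the boundary of the simplex, hence so does $|\nabla S|$. Let $A$ be the positive definite matrix with entries $1+1/m_j$ on the diagonal and $1$ elsewhere. We fix $B=\{S\le c_1\}$ with $c_1>\min S$ so large that
\begin{equation}\label{eq:bound}
 \nabla S\cdot A\nabla\overline W>0\quad\text{on }\pa B,
\end{equation}
and set $R_1=2\,{\rm diam}\,B+\max_B|A\nabla\overline W|$. Omitting variables that are absent, we write
\[
 X=(Q,Z,z),\qquad Y(X)=\big(Z,\ A\nabla\overline W(Q),\ \la_N^{-1}J\nabla\Phi(z)\big).
\]

It remains to define the section. Let $R$ and $\La_0$ be large constants and $\ell=|\log\eps|$. We set $\La=\La_0\ell$ in cases (I)--(III), $\La=\La_0$ in case (IV), and define $E$ by
\[
 e=-\eps^2\La+\eps\de\ell E .
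\]
For $p=1$ and $\xi=\pm R$ the equation $e^0=0$ has exactly two solutions $q$. They are simple and of opposite sign; see {\sc Step 1} below. Let $q_\pm$ be the one with $\xi q<0$. Let $\Sigma^\pm$ be the part of $\{\cH=c,\ \si=\pm R\eps\}$ where $(q,p,p_3,\dots,p_n)$ is near $(q_\pm,1,\dots,1)$. By the implicit function theorem the values of $\cH$, $e$ and $h_0-h_j$ determine $(q,p,p_3,\dots,p_n)$. Thus $(s,E,X)$ are coordinates on $\Sigma^\pm$.

\begin{prop}\label{prop:return}
The constants $R$ and $\La_0$ can be chosen such that the following holds for small $\eps$. A solution starting in $\Sigma^+\cup\Sigma^-$ with $|E|\le2$, $Q\in B$, $|Z|\le R_1+1$ and $z=z_0$ has a first, transversal return to this set at a time $T\asymp(\eps\La)^{-1}$. The return map either preserves both $\Sigma^\pm$ or exchanges them. The new coordinates, with $\hat s$ lifted to $\R$, satisfy as $\eps\to0$
\begin{align}
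 \hat s-s&=T_\eps+\Theta_\eps\big(\tau(E+\phi(s))+o(1)\big),\label{eq:ret-s}\\
 \hat E&=E+\phi(s)+\phi(\hat s)+o(1),\label{eq:ret-E}\\
 \hat X&=X+\eps T\big(Y(X)+o(1)\big).\label{eq:ret-X}
\end{align}
Here $T_\eps$ and $\Theta_\eps\to\infty$ depend only on $\eps$, and $\tau$ is a fixed continuous, strictly increasing function with $\tau(0)=0$. In cases {\rm(I)--(III)}, \eqref{eq:ret-s} reads
\begin{equation}\label{eq:ret-s2}
 \eps\ell(\hat s-s)=\frac{\sqrt8}{\La_0-E-\phi(s)}+o(1).
\end{equation}
All estimates are uniform in the initial data and in $z_0$. They remain uniform if $R$ is replaced by any number in $[R/2,2R]$.
\end{prop}

\begin{proof}
We call a state {\em admissible} if $\cH=c$, $\rho\le\rho_0$, the numbers $|e^0|$, $|\log p|$, $|\log p_3|,\dots,|\log p_n|$ are at most $1$, and
\begin{equation}\label{eq:adm}
\begin{gathered}
 -\tfrac32\le e/(\eps^2\La)\le-\tfrac12,\\
 S(Q)\le c_1+1,\quad |Z|\le R_1+2,\quad |\Phi|\le\eps,\quad |z-z_0|\le\rho_0 .
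\end{gathered}
\end{equation}
Here $\rho_0<1$ is small and fixed. We follow the solution as long as it is admissible, and show in {\sc Step 5} that this is the case up to the return. The constants in {\sc Steps} 1 and 2 do not depend on $R$ and $\La_0$, provided $\eps$ is small.

\step{1}{Pointwise estimates.}
The numbers $p_1,p_2$ are bounded above. If one of them tended to $0$ then $|a-b|$ would stay away from $0$, so $V^0$ would be bounded and $e^0\to\infty$. Hence $p_1,p_2$ are bounded away from $0$. Then $V^0$ is bounded, so $\xi^2+(a-b)^2$ is bounded away from $0$, and \eqref{eq:normal} applies.

The functions $V^0/\theta^2$ and $V^1/\theta^2$ are smooth in $(\al,p_1,p_2)$. For $\theta=0$ they equal $4\mu p_1p_2$ and $4\mu p_1p_2(a+b)$. Moreover
\[
 \log p-m_1\log p_1-m_2\log p_2=\frac{\mu q^2}{2p^2}+O(|q|^3),
\]
and the left hand side is at least a positive multiple of $q^2$. So \eqref{eq:adm} gives $q^2+\eps^2\La\le C\theta^2$. From $\cH=c$ and \eqref{eq:adm} we also get $h_j=O(\eps)$ for all $j$. Thus
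\[
 |q|\le C\theta,\qquad \rho^2\le C/\La,\qquad p,p_3,\dots,p_n=1+O(\eps),\qquad e^0=O(\eps).
\]
For large $\La_0$ admissibility can therefore be lost only through \eqref{eq:adm}. We set $\om=\theta+\rho$ and use $\eps=\theta\rho$ repeatedly. It follows that
\begin{equation}\label{eq:e}
\begin{aligned}
 e&=\tfrac12q^2-4\theta^2+O(\theta^2\om),& e_q&=q+O(\theta^2),\\
 e_p&=-q^2-8\theta^2+O(\theta^2\om),& \si e_\si&=8\theta^2+O(\theta^2\om),\\
 e_s&=-4\de\theta^2(\la_1+\la_2)\ka'+O(\de\theta^3),\quad& e_\si&=O(\theta^2/\rho).
\end{aligned}
\end{equation}
In case (IV) we have $e_s=0=\ka'$. In the same way, for $p=1$ the zeros of $e^0$ satisfy $|q|\le C\theta$, and in this range $e^0=\frac12q^2-4\theta^2+O(\theta^3)$, $e^0_q=q+O(\theta^2)$. This proves the statement used in the definition of $\Sigma^\pm$.

For $p=1$ we have $U=u(s)+\mu q\si u'(s)+\si^2U_2(s,\si,q)$ with $U_2$ smooth. If also $q=0$, the mean of $U$ over $s$ is independent of $\si$. Hence
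\[
 F(s,\si):=\frac1\mu\int_0^sU_\si\big|_{p=1,\,q=0}\,ds
\]
is smooth, periodic in $s$, and vanishes for $\si=0$. Since $p-1$ and $q\si$ are $O(\eps)$ we obtain
\begin{equation}\label{eq:U}
\begin{gathered}
 U_s=u'+O(\rho),\qquad U_q/\mu=\si u'+O(\rho^2+\eps),\\
 U_\si/\mu=F_s+qu'+O(\eps).
\end{gathered}
\end{equation}

\step{2}{The equations of the pair.}
From \eqref{eq:regular}, \eqref{eq:normal}, \eqref{eq:e} and \eqref{eq:U} we get
\begin{equation}\label{eq:motion}
 \dot s=1+O(\theta\om),\quad \dot\si=-q+O(\theta^2+\de\rho),\quad \dot q=e_\si-\de F_s+O(\de\theta).
\end{equation}
Together with $\dot z=O(\eps)$ this gives $\dot F=F_s-qF_\si+O(\theta\om)$. We introduce
\[
 w=q+\de F,\qquad \tilde e=e+\tfrac12(w^2-q^2)=e+O(\eps\de),
\]
so that $\dot w=e_\si+O(\de\theta)$. Now $\dot e=e_s/p+\de\{e,U\}+\eps\de\{e,W\}$, where
\[
\begin{aligned}
 \{e,U\}&=(q^2+8\theta^2)u'+8\theta^2u'-q(F_s+qu')+O(\theta^2\om)\\
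  &=16\theta^2u'-qF_s+O(\theta^2\om),\\
 \eps\{e,W\}&=O(\eps\theta+\eps\theta^2/\rho)=O(\theta^2\om).
\end{aligned}
\]
Using $F=\si F_\si+O(\rho^2)$ we also compute
\[
 \frac d{dt}\frac{w^2-q^2}2=\de F\dot w+\de q\dot F=\de qF_s+\de(8\theta^2-q^2)F_\si+O(\de\theta^2\om).
\]
The terms $\de qF_s$ cancel, and $8\theta^2-q^2=-2e+O(\theta^2\om)$. We arrive at the basic formula
\begin{equation}\label{eq:key}
 \frac{d\tilde e}{dt}=4\de\theta^2\psi'(s)+O\big(\de\theta^2\om+\de|e|\big).
\end{equation}

Next we set $\cU(\si)=4\si^{-2}+v(\si)$ and $\om_1=\theta+\rho\de/\eps\le\om$. For $|\xi|\ge1$ we have $W^0=\mu v+O(\theta)$ and $W^0_\si=\mu v'+O(\theta/\rho)$. Hence $e=\frac12q^2-\eps^2\cU+O(\theta^3)$ and $e_\si=-\eps^2\cU'+O(\theta^3/\rho)$. Since $\de\rho\le\theta\om_1$, it follows for $|\xi|\ge1$ that
\begin{equation}\label{eq:model}
\begin{gathered}
 \dot\si=-w+O(\theta\om_1),\qquad \dot w=-\eps^2\cU'(\si)+O(\theta^2\om_1/\rho),\\
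 e=\tfrac12w^2-\eps^2\cU(\si)+O(\theta^2\om_1).
\end{gathered}
\end{equation}

\step{3}{The four phases of the motion.}
For $|\xi|\ge R$ we have $\om_1\le1/R+o(1)$. If $R$ and $\La_0$ are large, \eqref{eq:adm} and \eqref{eq:model} yield
\begin{equation}\label{eq:mono}
 2\eps\le|\si\dot\si|\le3\eps\qquad\text{for }R\eps\le|\si|\le\La^{-1/2}.
\end{equation}
So in a first phase $|\si|$ increases from $R\eps$ to $\La^{-1/2}$.

In the second phase we use the variables $x=\La^{1/2}\si$ and $-w/(\eps\La^{1/2})$, and the time $\eps\La t$. Up to errors $O(\om_1)=o(1)$, \eqref{eq:model} becomes the first order system for
\begin{equation}\label{eq:outer}
 x''=-8x^{-3}+\La^{-3/2}v'(\La^{-1/2}x).
\end{equation}
The last term is small, and $\frac12x'^2-4x^{-2}$ is close to $[-\frac32,-\frac12]$. Hence the solution returns transversally to $|x|=1$, and this phase has duration $\asymp(\eps\La)^{-1}$. In a third phase $|\si|$ decreases to $R\eps$, again by \eqref{eq:mono}.

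In the fourth phase $|\xi|\le R$. In the time $t/\eps$ we have $(\xi',q')=(-e^0_q,e^0_\xi)+O(\eps)$, with $e^0$ evaluated at $p=1$. This function has no critical point. Indeed, $e^0_\xi=0$ forces $\xi=0$, and there
\[
 e^0_q=\frac{\la_2}b-\frac{\la_1}a+\frac{4(\la_1a+\la_2b)}{a^2-b^2}
\]
has the sign of $a-b$. Thus $\{e^0=0,\ |\xi|\le R\}$ is a compact one-dimensional manifold without equilibria. The limit flow enters it transversally at two boundary points and leaves it at the other two, $(\pm R,q_\pm)$. It carries the former bijectively to the latter. Consequently our solution reaches $\Sigma^+\cup\Sigma^-$ transversally after a further time $O(\eps)$, in the way stated in the proposition.

In the first and third phase $dt\asymp\rho\,|d\rho|/\eps$, and in the second $\theta\asymp\eps\La^{1/2}$. So on any admissible initial part of the four phases the elapsed time is $O(1/(\eps\La))$, and
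\begin{equation}\label{eq:int}
 \int\theta\,dt=O(1),\qquad \int\theta^2dt=O(\eps\ell),\qquad \int\big(\theta^2\om+|e|\big)dt=O(\eps).
\end{equation}

\step{4}{The change of $E$.}
By \eqref{eq:key} and \eqref{eq:int},
\begin{equation}\label{eq:dE}
 E(t)-E(0)=\frac1{\eps\ell}\int_0^t4\theta^2\psi'(s)\,dt+O(1/\ell).
\end{equation}
The fourth phase contributes $O(1/\ell)$. For $R\eps\le|\si|\le\sqrt\eps$ we have $\La\si^2\le\rho$, so \eqref{eq:model} gives $|\si\dot\si|=\sqrt8\,\eps(1+O(\om))$. In this range therefore
\begin{equation}\label{eq:log}
 4\theta^2dt=\sqrt2\,\eps\,\big|d\log|\si|\big|+O(\theta^2\om)\,dt .
\end{equation}
The outward passage through this range takes a time $O(1)$, and $t\le C\si^2/\eps$ during it. Hence $\theta^2|s(t)-s(0)|\le C\eps$, and we may freeze $\psi'$ at $t=0$. So this passage contributes $\phi(s(0))+O(1/\ell)$ to \eqref{eq:dE}.

While $|\si|\ge\sqrt\eps$, the function $\theta^2$ and its total variation are $O(\eps)$ by {\sc Step 3}. Since $\psi'(s)=\frac d{dt}\psi+O(\theta\om)$, an integration by parts shows that the contribution to \eqref{eq:dE} is $O(1/\ell)$. Thus
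\begin{equation}\label{eq:Emid}
 E(t)=E(0)+\phi(s(0))+O(1/\ell)\qquad\text{while }|\si(t)|\ge\sqrt\eps .
\end{equation}
By \eqref{eq:log}, any part of either passage through $R\eps\le|\si|\le\sqrt\eps$ changes $E$ by at most $\max|\phi|+o(1)$. Hence $|E(t)|\le3+2\max|\phi|$. If $\La_0>6+4\max|\phi|$, the first condition in \eqref{eq:adm} holds with strict inequalities.

\step{5}{Proof of \eqref{eq:ret-E} and \eqref{eq:ret-X}.}
The variable $X$ occurs only in cases (I)--(III), where $\rho=o(1)$ and the elapsed time is $O(1/(\eps\ell))$. For $j\in\{0,3,\dots,n\}$ we obtain from \eqref{eq:normal} and {\sc Step 1}
\begin{equation}\label{eq:slow}
\begin{aligned}
 \dot s_j&=1-h_j+2\eps u(s_j)+O(\theta^2+\eps\rho),\\
 \dot h_j&=-\eps^2m_j^{-1}W_{s_j}+\eps\nabla_zu(s_j)\cdot\dot z+O(\eps\theta^2\om+\eps^2\rho).
\end{aligned}
\end{equation}
Moreover $\dot\Phi=O(\eps^2)$ by \eqref{eq:z}. In view of \eqref{eq:int}, $X$ changes by $O(1/\ell)$ and $\Phi=O(\eps/\ell)$. So all of \eqref{eq:adm} holds strictly, and in all cases the solution completes the four phases. On the inward passage through $R\eps\le|\si|\le\sqrt\eps$ we have $T-t\le C\si^2/\eps$, so we may freeze $\psi'$ at $t=T$. This proves \eqref{eq:ret-E}.

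The error terms in \eqref{eq:slow} have integrals $o(\eps T)$ and $o(\eps^2T)$, respectively. By \eqref{eq:motion} and \eqref{eq:int}, the time mean over $[0,T]$ of a smooth periodic function of $s$ is its mean over a period, up to $o(1)$. The time means of $\rho$ and $\theta$ are $o(1)$. So the terms with $u$ have the same mean for all $j$, to the required order, and they drop out of $Q$ and $Z$. Up to $o(1)$, the mean of $W_{s_j}$ is $\pa_j\overline W(Q)$ for $j\ge3$ and $-\sum_i\pa_i\overline W(Q)$ for $j=0$. Together with \eqref{eq:z} this proves \eqref{eq:ret-X}.

\step{6}{Proof of \eqref{eq:ret-s}.}
We have $\hat s-s=T+O(1)$, and the time spent in $|\si|\le\sqrt\eps$ is $O(1)$. Set $e_1=-\eps^2\La+\eps\de\ell(E+\phi(s))$, with the initial values of $E$ and $s$. For $|\si|\ge\sqrt\eps$ we have $e-e_1=O(\eps\de)=O(\theta^2\om_1)$ by \eqref{eq:Emid}, so \eqref{eq:model} holds with $e_1$ in place of $e$. In the first and third phase this gives
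\[
 dt=\big(1+O(\om_1)\big)\big(2e_1+2\eps^2\cU(\si)\big)^{-1/2}|d\si| .
\]
In the second phase we compare with the solution of \eqref{eq:outer} which corresponds to the energy $e_1$. By Gronwall's lemma and transversality the durations agree up to a factor $1+O(\om_1)$. Therefore
\[
 T=\frac1\eps\,\cT\Big(\frac{e_1}{\eps^2}\Big)+O\Big(1+\int\om_1\,dt\Big),\qquad
 \cT(h):=2\int_0^{\si(h)}\frac{d\si}{\sqrt{2h+2\cU(\si)}},
\]
where $\si(h)$ is the first positive zero of $h+\cU$.

In cases (I)--(III) we have $\cT(h)=\sqrt8/|h|$, and the error is $o(T)$. This gives \eqref{eq:ret-s2}, hence \eqref{eq:ret-s} with $\Theta_\eps=1/(\eps\ell)$.

In case (IV) the error is $O(1)$. For large negative $h$ the zero $\si(h)$ is simple, so $\cT$ is smooth. It is positive and tends to $0$ as $h\to-\infty$. We can therefore choose $\La_0$ arbitrarily large with $\cT'(-\La_0)>0$. Since $e_1/\eps^2=-\La_0+\eps\ell(E+\phi(s))$, we obtain \eqref{eq:ret-s} with $T_\eps=\cT(-\La_0)/\eps$, $\Theta_\eps=\ell$ and $\tau(E)=\cT'(-\La_0)E$.
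\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:two}}\label{sec:proofs}

Theorem~\ref{thm:main} follows from Proposition~\ref{prop:return} by a degree argument. For Theorem~\ref{thm:two} we also need two known results. Part a) below is Katok's theorem \cite{Ka}; see \cite{LY} for flows. Part b) is the theorem of Burns and Weiss \cite{BW}, applied to a Poincar\'e map.

\begin{thm}\label{thm:known}
Consider a smooth vector field on a three-dimensional manifold.
\begin{itemize}
\item[a)] If its flow has positive topological entropy on a compact invariant set without equilibria, then it has a hyperbolic periodic orbit with a transversal homoclinic orbit.
\item[b)] If the stable and unstable manifolds of a hyperbolic periodic orbit have a topological crossing, then there is a compact invariant set as in a).
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
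We begin with b), where the signs play no role. Flows on surfaces have zero entropy \cite{Yo}, which settles $N=1$. If $N=2$ and $\Om$ is radial with center $0$, the rotations act freely on $\cF_2\Om$, and the levels of $\sum_j\la_j|x_j|^2$ modulo rotations are surfaces. The entropy on a compact invariant set is the supremum of the entropies on these levels, and it is unchanged by passing to the quotient \cite{Bo}. So it is zero.

Now we prove a). Every sufficiently negative $c$ corresponds to a small $\eps$ in \eqref{eq:normal}, where in case (III) we take $z_0=z_*$.

\step{1}{The return map on a box.}
By \eqref{eq:psi} there are $s_-<s_+<s_-+L$ with $\phi(s_-)\phi(s_+)<0$. From now on $\phi$ is evaluated at $z=z_*$. Let
\[
 \cB=[s_-,s_+]\times[-1,1]\times B\times\{|Z|\le R_1\}\times B',
\]
where $B'$ is a small closed disc around $z_*$ in the coordinates of Proposition~\ref{prop:circle} c). The return map is defined and continuous on the copies of $\cB$ in $\Sigma^+$ and $\Sigma^-$.

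This requires an argument only in case (III). For a solution starting at $z\in B'$ we apply Proposition~\ref{prop:return} with the base point $z_0=z$. Since $c$ and the section are kept fixed, this multiplies $\eps$ by a factor $1+O(|z-z_*|)$ and divides $R$ by it. The quantities $s$, $Q$, $e$ and $h_0-h_j$ do not depend on this choice. If $B'$ is small the hypotheses of the proposition are therefore met. We conclude that $\eps T\asymp1/\ell$, that the $z$-component of \eqref{eq:ret-X} holds as stated, and that the other formulas hold with $o(1)$ replaced by $o(1)+O(|z-z_*|)$.

Changing the sign of $z_2$ if necessary, the $z$-component of $Y$ is a positive function times $(z_2,mz_1^{2m-1})$. We choose a minimum point $Q_*$ of $S$ and set
\[
 Y_1(X)=\big(Z,\ Q-Q_*,\ (z_2,z_1)\big).
\]

\step{2}{A homotopy without solutions on the boundary.}
Let $\nu=\lfloor T_\eps/L\rfloor$, let $K$ be even, and let $\nu^i\in\{\nu,\nu+1\}$, $i\in\Z/K\Z$, be arbitrary. We look for $(s^i,E^i,X^i)_i\in\cB^K$. These points are placed all in $\Sigma^+$, or alternately in $\Sigma^+$ and $\Sigma^-$, according to the alternative in Proposition~\ref{prop:return}. Let $T^i$ be their return times. For $\vartheta\in[0,1]$ and $\beta^i=(1-\vartheta)\eps T^i+\vartheta/\ell$ consider the equations
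\begin{align}
 (1-\vartheta)\Theta_\eps^{-1}\big(\hat s^i-s^{i+1}-\nu^iL\big)+\vartheta\,\tau\big(E^i+\phi(s^i)\big)&=0,\label{eq:h1}\\
 (1-\vartheta)\big(\hat E^i-\phi(\hat s^i)\big)+\vartheta\big(E^i+\phi(s^i)\big)&=E^{i+1}-\phi(s^{i+1}),\label{eq:h2}\\
 X^i+\beta^i\Big((1-\vartheta)\frac{\hat X^i-X^i}{\eps T^i}+\vartheta Y_1(X^i)\Big)&=X^{i+1}.\label{eq:h3}
\end{align}
For $\vartheta=0$ they describe a periodic orbit of the return map with $\hat s^i=s^{i+1}+\nu^iL$. We claim that for small $\eps$ there is no solution on $\pa(\cB^K)$, whatever $K$, $(\nu^i)$ and $\vartheta$ are. To see this, consider any sequence of solutions with $\eps\to0$ and $\vartheta$ convergent.

By \eqref{eq:ret-X}, equation \eqref{eq:h3} is a perturbed Euler scheme with steps $\beta^i\asymp1/\ell$ for
\begin{equation}\label{eq:limit}
 \dot X=(1-\vartheta)Y(X)+\vartheta Y_1(X).
\end{equation}
We extend $(X^i)$ periodically, interpolate linearly, and put any chosen index at time $0$. By Arzel\`a-Ascoli the $z$-components converge, along a subsequence, to an entire solution in $B'$ of the $z$-component of \eqref{eq:limit}. The derivative of $z_1z_2$ along this equation is positive except at $z_*$, so the only such solution is $z_*$. Thus $z^i\to z_*$ uniformly in $i$, and the additional errors from {\sc Step 1} are $o(1)$.

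It follows that the $Q$-components converge to an entire solution in $B$ of
\[
 \ddot Q=(1-\vartheta)A\nabla\overline W(Q)+\vartheta(Q-Q_*),
\]
and the $Z$-components converge to $\dot Q$. At a time with $Q\in\pa B$ the function $S(Q)$ would be maximal, whereas $\frac{d^2}{dt^2}S(Q)\ge\nabla S\cdot\ddot Q>0$ by convexity and \eqref{eq:bound}. So $Q$ avoids $\pa B$. Taylor's formula on a time interval of length $1$ gives $|\dot Q|\le{\rm diam}\,B+\frac12\sup|\ddot Q|<R_1$.

Finally \eqref{eq:h1} and \eqref{eq:ret-s} give $E^i+\phi(s^i)=o(1)$. Then \eqref{eq:h2} and \eqref{eq:ret-E} give $E^{i+1}-\phi(s^{i+1})=o(1)$. Hence $E^i\to0$ and $\phi(s^i)\to0$ uniformly in $i$, so that $|E^i|<1$ and $s^i\ne s_\pm$. This proves the claim.

\step{3}{Symbolic dynamics.}
For $\vartheta=1$ the system splits. Equation \eqref{eq:h3} is affine with a unique, interior solution, because the eigenvalues $1\pm1/\ell$ of ${\rm id}+DY_1/\ell$ are not roots of unity. In \eqref{eq:h1} we may deform $\tau$ linearly to the identity. Then \eqref{eq:h1}, \eqref{eq:h2} are obtained from $(\phi(s^i),E^i)_i=0$ by an invertible linear map. Since $\phi(s_-)\phi(s_+)<0$, the Brouwer degree of the whole system on $\cB^K$ is $\pm1$. By {\sc Step 2} there is a solution for $\vartheta=0$.

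Let $\Xi$ be the set of points in the two copies of $\cB$ which have a full orbit under the return map in these copies, with all winding numbers $\nu^i$ in $\{\nu,\nu+1\}$. This set is compact and the return map is a homeomorphism of $\Xi$. The coding $\Xi\to\{\nu,\nu+1\}^\Z$ is continuous because $s_+-s_-<L$. Its image contains all periodic sequences, so it is onto. The return map therefore has entropy at least $\log2$ on $\Xi$. As the return times are bounded, the flow has positive entropy on the compact set swept out by $\Xi$, which contains no equilibrium. In case (II) this set belongs to the reduced system. Its preimage in $\cH^{-1}(c)$ is compact, invariant, and has it as a factor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
If $\Om$ is radial with center $0$ then (ii) holds with $I=\sum_j\la_j|x_j|^2$, and (iii) has been proved above. From now on $\Om$ is not radial.

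\step{1}{Reduction to the existence of chaotic sets.}
Suppose that each level $\cH^{-1}(c)$, $c\le c_0$, contains a compact invariant set without equilibria and with positive entropy. Then (iii) fails, and Theorem~\ref{thm:known} a) gives the transversal homoclinic orbits. We exclude (ii) by the classical argument; see \cite{Mo}. An analytic first integral $I$ is constant on the unstable manifold of the periodic orbit. By the inclination lemma this manifold accumulates on itself. So $I$ is constant on short analytic arcs transversal to it, hence on an open part of $\cH^{-1}(c)$, and there $dI\wedge d\cH=0$. By the coarea formula $dI\wedge d\cH$ vanishes on a set of positive measure. Since $\cF_2\Om$ is connected it vanishes identically.

For $\la_1\la_2>0$ the required sets have been constructed above. It remains to treat $\la_1=1$, $\la_2=-\ga$ with $0<\ga<1$. Here we use the adiabatic Melnikov method; compare \cite{KW}.

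\step{2}{A homoclinic loop in the half-plane.}
The half-plane problem is integrable, and its motions are described in \cite{KhW}. We derive what we need. In the notation of Corollary~\ref{cor:pair} we set
\[
 s=\frac{s_1-\ga s_2}{1-\ga},\qquad P=a-\ga b,\qquad \zeta=a-b,\qquad \mu=-\frac\ga{1-\ga}.
\]
With time measured in units of $\eps^2$ the equations are
\[
 \dot s=\eps\cH_P,\qquad \dot P=-\eps\cH_s,\qquad \mu\dot\xi=\cH_\zeta,\qquad \mu\dot\zeta=-\cH_\xi .
\]
On compact sets $\cH-(1+\ga^2)\log2\eps$ is smooth up to $\eps=0$, where it equals
\[
 K=\log a+\ga^2\log b+V^0 .
\]
The Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:KP}
 (1-\ga)K_P=\frac1a+\frac{\ga^2}b-\frac{4\ga(a+b)}{\xi^2+(a+b)^2}\ge\frac{(1-\ga)^2}{a+b}>0 .
\end{equation}
Now fix $P=1$, that is $a=1+\ga b$. The function $\chi(b)=K|_{\xi=0}$ satisfies
\[
 \chi'(b)=\frac\ga2\cdot\frac{(1+\ga)(a-b)^3-(1-\ga)(a+b)^3}{ab\,(a^2-b^2)} .
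\]
So $\chi$ has exactly one critical point $b_*$, a non-degenerate local maximum with value $c_*$. Beyond $b_*$ it decreases to $-\infty$ at $b=a$, and then it increases to $\infty$, passing $c_*$ at some $b_+$. For $b\ge b_*$ the function $K$ has positive derivative with respect to $\xi^2$, and its limit as $\xi\to\infty$ exceeds $c_*$. Hence $(\xi,b)=(0,b_*)$ is a hyperbolic saddle. It has the homoclinic loop $\xi^2=f(1+\ga b,b)$, $b_*<b\le b_+$, where
\[
 f(a,b)=\frac{4ab}{\exp\Psi-1}-(a-b)^2,\qquad \Psi=\frac{\log a+\ga^2\log b-c_*}\ga .
\]

\step{3}{The splitting of the loop.}
If some boundary component $\Ga$ is not a circle we set $(\de,\psi,V)=(\eps,\ka,V^1)$. Otherwise $\Ga$ is the outer circle and $(\de,\psi,V)=(\eps^2,k(x,x)|_\Ga,P^2)$. In both cases $\psi$ is not constant, and by Section~\ref{sec:exp}
\[
 \cH_s=\de\big(\psi'(s)V+O(\eps)\big)\quad\text{in $C^1$ near the loop.}
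\]
By \eqref{eq:KP} we can use $(\xi,\zeta,s)$ as coordinates near the loop on the level $c=(1+\ga^2)\log2\eps+c_*$, and divide the vector field by $\cH_P$. We obtain a slow-fast system with $s'=\eps$ and $P'=-\eps\cH_s/\cH_P$. For $\eps=0$ the saddles form a normally hyperbolic circle. By Fenichel's theorem \cite{Fe} it persists for small $\eps>0$ as a hyperbolic periodic orbit, together with its stable and unstable manifolds. These meet the section $\xi=0$ near $b=b_+$, on which $(s,P)$ are coordinates, in graphs $P=P^{\rm s}(s)$ and $P=P^{\rm u}(s)$.

As $\eps\to0$ the half-orbits through these graphs converge locally uniformly to the loop. They approach the periodic solution with the same value of $s$ exponentially, uniformly in $\eps$. We integrate $P'$ along both half-orbits and subtract the same integrals along the periodic solution. Dominated convergence yields
\[
 P^{\rm u}(s)-P^{\rm s}(s)=-\eps\de\Big(\psi'(s)\int_{\rm loop}(V-\beta K_P)\,dt+o(1)\Big).
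\]
Here $\beta$ is the value of $V/K_P$ at the saddle, and $t$ is the time before the division by $\cH_P$. If the integral is not zero then $P^{\rm u}-P^{\rm s}$ changes sign, and Theorem~\ref{thm:known} b) provides the sets required in {\sc Step 1}.

If $V=P^2$ we use Euler's identity $PK_P+\xi K_\xi+\zeta K_\zeta=1+\ga^2$. It gives $\beta=1/(1+\ga^2)$ and $V-\beta K_P=\beta\mu(\zeta\dot\xi-\xi\dot\zeta)$ on the loop. So the integral is a non-zero multiple of the enclosed area.

If $V=V^1$ we may replace $K_P$ by $K_a=K_P+K_\zeta$, because $\int K_\zeta\,dt=\mu\int d\xi=0$. With $K'=\pa K/\pa(\xi^2)$ we have $K_a=-K'f_a$ and $dt=\ga|db|/(2K'\sqrt f)$ on the loop. Hence the integral equals $-\ga M(\ga)$, where
\begin{equation}\label{eq:M}
 M(\ga)=\int_{b_*}^{b_+}\frac{(a+b)\big(f-(a-b)^2\big)-\beta f_a}{\sqrt f}\,\bigg|_{a=1+\ga b}\,db .
\end{equation}

\step{4}{The zeros of $M$.}
On the line $a=1+\ga b$ the function $f$ has a non-degenerate double zero at $b_*$ and a simple zero at $b_+$, and it is positive in between. The numerator in \eqref{eq:M} vanishes at $b_*$. Therefore $M$ is real analytic on $(0,1)$. We show that it is positive for small $\ga$.

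As $\ga\to0$ we have $b_*=\ga/3+O(\ga^3)$ and $\beta=O(\ga^2)$. Writing $b=b_*t$ we find
\[
 \Psi=b_*(3+t+3\log t)\big(1+O(\ga)\big)\qquad\text{uniformly for }b_*\le b\le3 .
\]
Hence $\Psi\asymp b$, $\beta f_a=O(\ga/b)$, and
\[
 f=\frac{4t}{3+t+3\log t}-1+O(b).
\]
The fraction equals $1$ at $t=1$ and increases strictly. So $f$ is bounded away from $0$ for $2b_*\le b\le b_0$, if $b_0$ is small and fixed. For $1\le t\le2$ both $f$ and the numerator are smooth in $(t,\ga)$ up to $\ga=0$, and the double zero of $f$ stays non-degenerate. Thus the integrand is uniformly bounded on $(b_*,b_0]$. On compact subsets of $(0,3]$ the function $f$ converges in $C^1$ to
\[
 f_0(b)=\frac{4b}{\exp b-1}-(1-b)^2=3-b^2+\sum_{j=1}^\infty\frac{8b^2}{b^2+4\pi^2j^2}.
\]
As a function of $b^2$ this is concave with derivative at most $-\frac23$. So $f_0$ has a unique positive zero $b_1$. It is simple, $b_1^2\le\frac92$, and $f_0\ge3(1-b^2/b_1^2)$ on $[0,b_1]$. The limit integrand is increasing in $f_0$. We insert the lower bound, substitute $b=b_1\sin\varphi$, and obtain
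\[
\begin{aligned}
 \lim_{\ga\to0}M(\ga)&=\int_0^{b_1}(1+b)\Big(\sqrt{f_0}-\frac{(1-b)^2}{\sqrt{f_0}}\Big)db\\
 &\ge\frac{b_1}{\sqrt3}\Big(\frac\pi4(1+b_1^2)+2b_1-\frac23b_1^3\Big)\ge\frac{b_1^2}{\sqrt3}\Big(\frac\pi2-1\Big)>0 .
\end{aligned}
\]
Consequently the zeros of $M$ are bounded away from $0$ and can accumulate only at $1$. The theorem follows with $\cE=\{-1\}\cup\{-\ga,-1/\ga:\ 0<\ga<1,\ M(\ga)=0\}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} S.~Aubry, G.~Abramovici: Chaotic trajectories in the standard map. The concept of anti-integrability. Physica D {\bf 43} (1990), 199--219.

\bibitem{BDG} T.~Bartsch, Q.~Dai, B.~Gebhard: Periodic solutions of $N$-vortex type Hamiltonian systems near the domain boundary. SIAM J. Appl. Math. {\bf 78} (2018), 977--995.

\bibitem{BG} T.~Bartsch, B.~Gebhard: Global continua of periodic solutions of singular first-order Hamiltonian systems of $N$-vortex type. Math. Ann. {\bf 369} (2017), 627--651.

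\bibitem{BMP} T.~Bartsch, A.~M.~Micheletti, A.~Pistoia: The Morse property for functions of Kirchhoff-Routh path type. Discrete Contin. Dyn. Syst. Ser. S {\bf 12} (2019), 1867--1877.

\bibitem{Bo} R.~Bowen: Entropy for group endomorphisms and homogeneous spaces. Trans. Amer. Math. Soc. {\bf 153} (1971), 401--414.

\bibitem{BW} K.~Burns, H.~Weiss: A geometric criterion for positive topological entropy. Comm. Math. Phys. {\bf 172} (1995), 95--118.

\bibitem{DGK} T.~D.~Drivas, D.~Glukhovskiy, B.~Khesin: Pensive billiards, point vortices, and the silver ratio. arXiv:2408.03279.

\bibitem{FW} J.~F\'ejoz, Q.~Wang: On the dynamics of two vortices in a domain. arXiv:2611.37638.

\bibitem{Fe} N.~Fenichel: Geometric singular perturbation theory for ordinary differential equations. J. Differential Equations {\bf 31} (1979), 53--98.

\bibitem{Ha} P.~Hartman: On boundary value problems for systems of ordinary, nonlinear, second order differential equations. Trans. Amer. Math. Soc. {\bf 96} (1960), 493--509.

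\bibitem{KW} T.~J.~Kaper, S.~Wiggins: Lobe area in adiabatic Hamiltonian systems. Physica D {\bf 51} (1991), 205--212.

\bibitem{Ka} A.~Katok: Lyapunov exponents, entropy and periodic orbits for diffeomorphisms. Publ. Math. IH\'ES {\bf 51} (1980), 137--173.

\bibitem{KhW} B.~Khesin, H.~Wang: The golden ratio and hydrodynamics. arXiv:2104.02225.

\bibitem{KC} J.~Koiller, S.~P.~Carvalho: Non-integrability of the 4-vortex system: analytical proof. Comm. Math. Phys. {\bf 120} (1989), 643--652.

\bibitem{LY} Z.~Lian, L.-S.~Young: Lyapunov exponents, periodic orbits, and horseshoes for semiflows on Hilbert spaces. J. Amer. Math. Soc. {\bf 25} (2012), 637--665.

\bibitem{Lin} C.~C.~Lin: On the motion of vortices in two dimensions I. Existence of the Kirchhoff-Routh function. Proc. Nat. Acad. Sci. USA {\bf 27} (1941), 570--575.

\bibitem{Mo} J.~Moser: {\em Stable and Random Motions in Dynamical Systems.} Princeton University Press, 1973.

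\bibitem{Su} N.~Suita: Capacities and kernels on Riemann surfaces. Arch. Rational Mech. Anal. {\bf 46} (1972), 212--217.

\bibitem{Ya} C.~Yang: Vortex motion of the Euler and lake equations. J. Nonlinear Sci. {\bf 31} (2021).

\bibitem{Yo} L.-S.~Young: Entropy of continuous flows on compact 2-manifolds. Topology {\bf 16} (1977), 469--471.

\bibitem{Zi} S.~L.~Ziglin: Nonintegrability of a problem on the motion of four point vortices. Soviet Math. Dokl. {\bf 21} (1980), 296--299.

\end{thebibliography}

\end{document}
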